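\documentclass{amsart}
\usepackage{amssymb,latexsym,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{alg}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\dist}[1]{\langle #1\rangle}
\newcommand{\Reduce}{\textsc{Reduce}}
\newcommand{\Merge}{\textsc{Merge}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title{Faster factoring of polynomials over the rationals}
\author{Claude}
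\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in\Z[X]$ have degree $n$ and coefficients of $h$ bits, let $\omega$ be
the exponent of matrix multiplication, and let $\e>0$. We factor $f$ over $\Q$
by a Las Vegas algorithm in $\Ot(n^{\omega+1+\e}+n^{1+\e}h)$ expected bit
operations, and deterministically in $\Ot(n^{\omega+\e}(n+h))$ bit operations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\in\Z[X]$ have degree $n$ and satisfy $\|f\|_2\le 2^h$, where $h\ge1$. We
show that for every $\e>0$ the factorization of $f$ in $\Q[X]$ can be computed,
always correctly, with an expected number of
\begin{equation}\label{eq:main}
\Ot\bigl(n^{\omega+1+\e}+n^{1+\e}h\bigr)
\end{equation}
bit operations, where $\omega$ is the exponent of matrix multiplication. No
unproved hypothesis is used.

Most algorithms for this problem begin like that of Zassenhaus~\cite{Zas}. One
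picks a prime $p$ modulo which $f$ is squarefree, splits $f$ into $r$
irreducible factors modulo $p$, and lifts them to a power of $p$. It remains to
decide which of these $p$-adic factors belong to the same rational factor.
Trying all subsets takes exponential time. Lenstra, Lenstra and
Lov\'asz~\cite{LLL} obtained the first polynomial bound by recovering a rational
factor from a single $p$-adic one, using a lattice of rank about $n$ with
entries of $O(n(n+h))$ bits. Sch\"onhage~\cite{Sch84} brought the cost down to
about $n^6+n^4h^2$.

Van Hoeij~\cite{Hoe} treated the grouping as a knapsack problem in $r$ unknowns.
Belabas, van Hoeij, Kl\"uners and Steel~\cite{BHKS} expressed this knapsack
through logarithmic derivatives, and proved that it is solved in polynomial time
once all $p$-adic factors are known to $O(n(n+h))$ bits. This is the theorem
that we sharpen. Van Hoeij and Novocin~\cite{HN}, following Belabas~\cite{Bel},
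feed the knapsack to LLL a few bits at a time. They bound the lattice work by
$O(n^3r^4+n^2r^4h)$ with classical arithmetic; see \cite{HHN} for a version with
$O(r^3)$ swaps. Over $\F_q(t)$ the quadratic precision has been replaced by a
linear one \cite{BLSSW,Lec}, but those proofs differentiate with respect to $t$
and do not carry over to $\Q$.

Lattice reduction has also become faster. For rank $d$ and entries of $\beta$
bits, its cost is quasi-linear in $\beta$ by \cite{NSV}, and Neumaier and
Stehl\'e~\cite{NS} proved the bound $O(d^{4+\e}\beta^{1+\e})$. For the lattice
of \cite{LLL} this is about $n^5(n+h)$. Qin and Sun~\cite{QS} report that a
recent preprint of Zhou, Wang and Wang, which we have not seen, achieves
$\Ot(d^4)$ when $\beta$ and the logarithm of the condition number are
$O(d\log d)$. The algorithms of Kirchner, Espitau and Fouque~\cite{KEF} and of
Ryan and Heninger~\cite{RH} reach the exponent $\omega$, and \cite{KEF} saves a
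further factor $d$ on knapsack lattices, but these analyses are heuristic.

For $h=O(n)$, the best published bound for factoring that we know of is
$n^{6+o(1)}$. In this range \eqref{eq:main} is $O(n^{3.38})$ by \cite{ADV}, and
the recently announced bound $\omega\le9/4$ of \cite{OAI} lowers the exponent to
$13/4+\e$. For $h\ge n^\omega$, the bound \eqref{eq:main} is the size of the
input up to $n^\e$ and logarithmic factors. To obtain it we show that linear
precision suffices on average over the $p$-adic factors, and we compress the
knapsack into a single lattice of rank $2r$ with entries of $O(r^{1+\e})$ bits.
We then prove that such a lattice can be reduced with the exponent $\omega$, at
the price of an approximation factor $2^{O(r^{1+\e})}$. The same reduction gives
a deterministic algorithm of cost $\Ot(n^{\omega+\e}(n+h))$. We treat only the
field $\Q$, and we make no claim about practical speed.

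\section{Notations}\label{sec:not}

Logarithms are to base $2$, and time means bit operations on a random access
machine. We fix a rational $\e\in(0,1]$ and put $\theta:=\omega+\e$. Two
$m\times m$ integer matrices with $\beta$-bit entries can then be multiplied in
time $\Ot(m^\theta\beta)$. The symbol $\Ot$ hides a power of the logarithm of
the input size. This power and the implied constants may depend on $\e$. We use
freely the quasi-linear algorithms for multiplication, division, radix
conversion, remainder trees, Chinese remaindering, evaluation, interpolation,
gcds over $\Z$ and $\F_p[X]$, and multifactor Hensel lifting
\cite[Chapters 8--11 and 15]{GG}. For $y\in\R/\Z$ we write $\dist y$ for the
distance from $y$ to $0$, and $\ex(y):=\exp(2\pi\sqrt{-1}\,y)$. An unmarked norm
is the Euclidean norm or its operator norm.

Unless stated otherwise, $f$ is primitive and squarefree of degree $n\ge2$, with
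leading coefficient $\ell_f$, and $p\le(nh)^{O(1)}$ is a prime not dividing
$\ell_f\disc(f)$. We write
$$ f=\ell_ff_1\cdots f_r\in\Z_p[X],\qquad f=\pm g_1\cdots g_s\in\Z[X], $$
where the \emph{local factors} $f_i$ are monic and irreducible of degree $d_i$,
and the $g_j$ are irreducible. Let $w_j\in\{0,1\}^r$ indicate the local factors
of $g_j$, and let $W:=\Z w_1+\dots+\Z w_s$. If $e\in\Z^r\setminus W$, then no
nonzero multiple of $e$ lies in $W$. Following \cite{BHKS}, put
$$ \Phi_i:=ff_i'/f_i,\qquad \Phi(e):=\sum_ie_i\Phi_i\in\Z_p[X]_{<n}
\quad(e\in\Z^r). $$
Then $\Phi(e)\equiv e_if' \bmod f_i$, and $\Phi(w_j)=fg_j'/g_j\in\Z[X]$.

The Mahler measure $M$ is multiplicative. For nonzero $A\in\Z[X]$ it satisfies
$1\le M(A)\le\|A\|_2\le\|A\|_1\le2^{\deg A}M(A)$, and $M(A')\le\deg(A)M(A)$ by
\cite{Mah}. Let $\tau\ge h+2n$ be an integer, to be chosen later. For all $j$
and every divisor $u$ of $f$ in $\Z[X]$ we get
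\begin{equation}\label{eq:bounds}
M(u),\quad \|u'\|_1,\quad \|(\ell_f/\ell_u)u\|_1,\quad \|\Phi(w_j)\|_1\ \le\ 2^\tau .
\end{equation}
Let $P$ be the least power of $p$ that exceeds $2^{4\tau}$, so that
$\log P=O(\tau)$. The next two lemmas are standard.

\begin{lemma}\label{lem:res}
Let $f_i$ divide $g=g_j$. Let $A\in\Z[X]$ have degree at most $D$ and satisfy
$A\equiv0\bmod(P^\mu,f_i)$. If $P^{\mu d_i}>\|A\|_1^{\deg g}M(g)^D$, then
$g\mid A$.
\end{lemma}
\begin{proof}
The integer $\ell_g^D\prod_{g(\alpha)=0}A(\alpha)$ has absolute value at most
$\|A\|_1^{\deg g}M(g)^D$. All roots of $g$ are integral over $\Z_p$, and
$P^\mu\mid A(\alpha)$ for the $d_i$ roots of $f_i$. So this integer is divisible
by $P^{\mu d_i}$, and therefore vanishes.
\end{proof}

\begin{lemma}\label{lem:test}
Given the $f_i\bmod P$ and a partition of $\{1,\dots,r\}$, one can decide in
time $\Ot(n\tau)$ whether every class is the set of local factors of a divisor
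of $f$ in $\Z[X]$, and if so compute these divisors.
\end{lemma}
\begin{proof}
For a class $S$, lift $\ell_f\prod_{i\in S}f_i\bmod P$ to a polynomial with
coefficients in $(-P/2,P/2]$, and let $g_S$ be its primitive part. By
\eqref{eq:bounds}, the condition holds if and only if $\prod_Sg_S=\pm f$. In
that case $\prod_S\|g_S\|_1\le2^\tau$. We check this inequality first, and
multiply out only if it holds.
\end{proof}

\section{General description}\label{sec:gen}

There are three steps. Two of them need longer arguments for their running
times, which are given in Sections~\ref{sec:lat} and~\ref{sec:lift}.

\subsection{Lift unevenly}
We lift $f_i$ to precision $P^{\mu_i}$, where the \emph{weights} $\mu_i$ are
positive integers. Call the weights \emph{sufficient} if every $g_j$ has at
least one local factor $f_i$ with $\mu_id_i\ge\deg g_j$. The precision of
\cite{BHKS} corresponds to taking every $\mu_i$ of order $n$.

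\begin{theorem}\label{thm:prec}
Suppose that the weights are sufficient. Let $e\in\Z^r$ and $H\in\Z[X]_{<n}$
satisfy $\|e\|_\infty\le2^\tau$, $\|H\|_1\le2^{2\tau}$ and
$$ H\equiv e_if' \bmod (P^{\mu_i},f_i)\qquad(1\le i\le r). $$
Then $e\in W$.
\end{theorem}
\begin{proof}
Call $g_j$ \emph{settled} if $e$ takes a constant value $c_j$ on its local
factors and $g_j\mid H-c_jf'$. It suffices to show that every $g_j$ is settled.
Let $G$ be the product of the settled factors, and suppose that $u:=f/G$ has
degree $n'>0$. Now $\Phi(w_j)$ is congruent to $f'$ modulo $g_j$ and to $0$
modulo the other irreducible factors. By Gauss's lemma,
$$ H-\sum_{g_j\text{ settled}}c_j\Phi(w_j)=GH_1
\quad\text{with } H_1\in\Z[X]_{<n'} . $$
We have $M(H_1)\le\|GH_1\|_1\le(n+1)2^{2\tau}$, and hence
$\|H_1\|_1\le2^{3\tau-1}$.

Among the irreducible factors of $u$, choose $g$ with $\log M(g)/\deg g$
minimal. Then $M(g)^{n'}\le M(u)^{\deg g}$. Choose $f_i\mid g$ with
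$\mu_id_i\ge\deg g$, and put $A:=H_1-e_iu'$. Then $\|A\|_1\le2^{3\tau}$ and
$GA\equiv H-e_if'\bmod u$. Since $G$ is a unit modulo $(p,f_i)$, it follows that
$A\equiv0\bmod(P^{\mu_i},f_i)$. Moreover,
$$ \|A\|_1^{\deg g}M(g)^{n'}\le\bigl(2^{3\tau}M(u)\bigr)^{\deg g}
\le2^{4\tau\deg g}<P^{\mu_id_i}. $$
Lemma~\ref{lem:res} gives $g\mid A$, and so $g\mid H-e_if'$. For every local
factor $f_l$ of $g$ we deduce $(e_i-e_l)f'\equiv0\bmod(P,f_l)$. Here $f'$ is a
unit and $|e_i-e_l|<P$, so $e_l=e_i$. Thus $g$ is settled, a contradiction.
\end{proof}

We do not know the $g_j$, but sufficient weights of small average can be
guessed. Let $\nu:=\lceil\log n\rceil$ and $L:=2\nu+8$. Draw the $\mu_i$
independently from $\{1,2,4,\dots,2^\nu\}$, with
$\Pr[\mu_i\ge2^j]=\min(1,L2^{-j})$ for $0\le j\le\nu$.

\begin{lemma}\label{lem:weights}
With probability at least $7/8$, these weights are sufficient and
\begin{equation}\label{eq:total}
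\sum_id_i\mu_i\le16L(\nu+1)n .
\end{equation}
\end{lemma}
\begin{proof}
Let $D=\deg g_j$. If $f_i\mid g_j$, then $\mu_id_i\ge D$ has probability at
least $\min(1,Ld_i/(2D))$. These $d_i$ add up to $D$, so the condition fails for
$g_j$ with probability at most $\exp(-L/2)\le1/(16n)$. Also
$\E\mu_i\le L(\nu+1)$, so by Markov's inequality \eqref{eq:total} fails with
probability at most $1/16$.
\end{proof}

With $\tau=h+2n$, the average precision is thus $O((n+h)\log^2n)$ bits. The
algorithm will use a value of $\tau$ that is larger by $O(r^{2+\e})$.

\subsection{Compress}
We replace the congruences of Theorem~\ref{thm:prec} by one approximate linear
equation modulo $1$, in which $H$ no longer appears. Let $K\ge1$ be an integer
and assume $\tau\ge h+2n+2K$. Put
$$ \mathcal R:=\prod_i\Z_p[X]/(P^{\mu_i},f_i),\qquad
\varrho:=\lfloor2^{-\tau-K}P\rfloor . $$
Let $\psi:\mathcal R\to\R/\Z$ be a uniformly random additive character. For
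$0\le k<n$ let $\lambda_k$ be an integer, depending only on $\psi$, with
$\dist{\psi(X^k)-\lambda_k/P}\le1/P$. Let the $\rho_k$ be uniform in
$\{0,\dots,\varrho-1\}$, independent of each other and of $\psi$. For
$A=\sum A_kX^k\in\Z_p[X]_{<n}$ define
$$ \Theta(A):=\psi(A)+\frac1P\sum_k(\rho_k-\lambda_k)A_k\in\R/\Z, $$
where the sum is read modulo $P$. Finally put
$\chi:=(\Theta(\Phi_1),\dots,\Theta(\Phi_r))$, so that
$\chi\cdot e=\Theta(\Phi(e))$.

\begin{proposition}\label{prop:char}
For any weights and any random choices, $\dist{\chi\cdot w_j}\le2^{-K}$ for all
$j$. If the weights are sufficient, then for every $e\in\Z^r\setminus W$ with
$\|e\|_\infty\le2^K$ and every integer $0\le N\le K$,
$$ \Pr\bigl[\dist{\chi\cdot e}\le2^{-N-1}\bigr]\le5\cdot2^{-N}. $$
\end{proposition}
\begin{proof}
We have $\dist{\Theta(X^k)}\le\varrho/P\le2^{-\tau-K}$, so the first claim
follows from \eqref{eq:bounds}. For the second, we first prove
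\begin{equation}\label{eq:fourier}
|\E\ex(\chi\cdot e)|\le2^{-K}\qquad
\text{for all } e\notin W \text{ with } \|e\|_\infty\le2^\tau .
\end{equation}
Let $H=\sum H_kX^k$ be the lift of $\Phi(e)\bmod P$ with coefficients in
$(-P/2,P/2]$. Then
$$ \chi\cdot e=\psi(\Phi(e)-H)+\frac1P\sum_k\rho_kH_k
+\sum_kH_k\Bigl(\psi(X^k)-\frac{\lambda_k}P\Bigr). $$
If $\|H\|_1>2^{2\tau}$, then $|H_k|>2^{2\tau}/n$ for some $k$. Averaging over
this $\rho_k$ alone gives a geometric sum, whence
$$ |\E\ex(\chi\cdot e)|\le\frac P{2\varrho|H_k|}\le n2^{K-\tau}\le2^{-K}. $$
If $\|H\|_1\le2^{2\tau}$, then $\Phi(e)-H$ is nonzero in $\mathcal R$ by
Theorem~\ref{thm:prec}, so $\E\ex(\psi(\Phi(e)-H))=0$. The second term is
independent of $\psi$, and the third is within $\|H\|_1/P$ of $0$. Hence
$|\E\ex(\chi\cdot e)|\le2\pi2^{2\tau}/P\le2^{-K}$. This proves
\eqref{eq:fourier}.

Now let $\|e\|_\infty\le2^K$ and $Q:=2^N$. The Fej\'er kernel
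$F(y)=\sum_{|m|<Q}(1-|m|/Q)\ex(my)$ is nonnegative, and it is at least
$4Q/\pi^2$ when $\dist y\le1/(2Q)$. Applying \eqref{eq:fourier} to the vectors
$me$ with $0<|m|<Q$ gives $\E F(\chi\cdot e)\le2$. Markov's inequality bounds
the probability by $\pi^2/(2Q)\le5/Q$.
\end{proof}

By Proposition~\ref{prop:lift} below, if \eqref{eq:total} holds then $\chi$ can
be drawn in expected time $\Ot(n^{1+\e}\tau)$.

\subsection{Solve one knapsack}
We shall need $K$ of order $r^{2+\e}$, and a lattice with entries of that length
would be too costly. So we cut the long equation into many short ones and impose
them all at once. In \cite{Bel,HN} such blocks of digits are used one after the
other. Using them together is analogous to the partial linearization of
polynomial matrices~\cite{GSSV}.

\begin{lemma}\label{lem:window}
Let $Q\ge2$ be an integer and $y\in\R/\Z$. If $\dist{Q^jy}\le1/(2Q)$ for
$0\le j<m$, then $\dist y\le1/(2Q^m)$.
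\end{lemma}
\begin{proof}
If $\dist y\le1/(2Q^j)$ with $j<m$, then $Q^j\dist y=\dist{Q^jy}\le1/(2Q)$. The
claim follows by induction on $j$.
\end{proof}

Put $a(d):=\lceil1000\,d^{1+\e}\rceil$. The following is proved in
Section~\ref{sec:lat}.

\begin{proposition}\label{prop:knap}
Let $m\le2d$, $\kappa\ge1$ and $t\ge0$ be integers. Let
$\xi_1,\dots,\xi_m\in(\R/\Z)^d$ be given by integers
$\Xi_{ji}\in[0,2^\kappa)$ with $\dist{\xi_{ji}-2^{-\kappa}\Xi_{ji}}\le2^{-\kappa}$.
Define the \emph{size} of $e\in\Z^d$ as
$$ \max\bigl(\|e\|_\infty,\ 2^\kappa\dist{\xi_1\cdot e},\ \dots,\
2^\kappa\dist{\xi_m\cdot e}\bigr). $$
In deterministic time $\Ot(d^\theta(\kappa+t))$ one can compute at most $3d$
vectors of size at most $2^{t+a(d)}$, whose $\Z$-span contains every vector of
size at most $2^t$.
\end{proposition}

\subsection{Conclude}
\begin{theorem}\label{thm:main}
For every $\e>0$ there are Las Vegas algorithms for the following tasks.
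\begin{enumerate}
\item Given $f$ and $p$ as in Section~\ref{sec:not}, and the $r$ irreducible
factors of $f\bmod p$, compute $g_1,\dots,g_s$ in expected time
$$ \Ot\bigl(r^{\omega+1+\e}+n^{1+\e}(h+n+r^2)\bigr). $$
\item Given any $f\in\Z[X]$ of degree $n\ge1$ with $\|f\|_2\le2^h$, compute its
factorization in $\Q[X]$ in expected time $\Ot(n^{\omega+1+\e}+n^{1+\e}h)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Put
$$ a:=a(r),\quad v:=a+8,\quad \kappa:=a+v+1,\quad K:=\kappa+rv,\quad
\tau:=h+2n+2K. $$
Lift the local factors modulo $P$, and repeat the following trial until it
succeeds. Draw the weights, and give up if \eqref{eq:total} fails. Draw $\chi$.
Apply Proposition~\ref{prop:knap} with $t=0$ to the $r$ vectors $2^{jv}\chi$,
$0\le j<r$. Partition $\{1,\dots,r\}$ by putting two indices in the same class
when every output vector has equal entries at these indices. Test this partition
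with Lemma~\ref{lem:test}.

By Proposition~\ref{prop:char}, every $w_j$ has size at most $1$. So the span of
the output always contains $W$, and our partition always refines the one given
by the $g_j$. If the test succeeds, the divisors found are therefore
irreducible.

If all output vectors lie in $W$, the two partitions agree and the test
succeeds. An output vector $e$ satisfies $\|e\|_\infty\le2^a$ and
$\dist{2^{jv}\chi\cdot e}\le2^{-v-1}$ for $0\le j<r$. Lemma~\ref{lem:window}
gives $\dist{\chi\cdot e}\le2^{-rv-1}$. For sufficient weights, the probability
that any $e\notin W$ has these two properties is at most
$$ 2^{(a+2)r}\cdot5\cdot2^{-rv}=5\cdot2^{-6r}<1/8 $$
by Proposition~\ref{prop:char}. By Lemma~\ref{lem:weights}, a trial thus
succeeds with probability at least $3/4$.

We have $\kappa=O(r^{1+\e})$ and $\tau=O(h+n+r^{2+\e})$. By
Propositions~\ref{prop:knap} and~\ref{prop:lift}, a trial costs
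$\Ot(r^{\theta+1+\e}+n^{1+\e}\tau)$. Replacing $\e$ by $\e/2$ gives the bound.

(2) The primitive squarefree part of $f$ is found with one gcd, in expected time
$\Ot(n^2+nh)$ \cite[Chapter 11]{GG}. Its norm is at most $2^{h+n}$. The product
of its leading coefficient and its discriminant has $\Ot(n(n+h))$ bits. So a
random prime below a suitable bound $\Ot(n(n+h))$ is admissible with probability
at least $1/2$, and this is tested by a gcd modulo $p$. Factoring modulo $p$
takes expected time $\Ot(n^2)$ \cite[Chapter 14]{GG}. Now apply (1), and use
$r\le n$ and $\omega\ge2$. The multiplicity of $g_j$ equals the multiplicity of
any of its local factors in the primitive part of the input modulo $p$.
\end{proof}

\section{The lattice reduction}\label{sec:lat}

Let $b_1,\dots,b_d$ be a lattice basis with Gram--Schmidt vectors $b_i^*$. Its
\emph{profile} is the sequence $x_i:=\log\|b_i^*\|$. We reduce overlapping
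blocks recursively, in the tradition of \cite{Sch84,KS,NS,KEF,RH}. The
difficulty is to bound the total precision of the recursive calls, and
Lemma~\ref{lem:sweep} does this.

Let $x=(x_1,\dots,x_m)$ be a real sequence. Its \emph{spread} is
$\max x-\min x$. Its \emph{drop}, a notion taken from \cite{RH}, is the Lebesgue
measure of
$$ Y:=\bigcup_{i<m}\{y: x_{i+1}<y<x_i\}. $$
A \emph{cut} is an index $i<m$ with $\max_{l\le i}x_l\le\min_{l>i}x_l$. The cuts
divide the indices into intervals, which we call \emph{pieces}. A \emph{move} at
$i$ with \emph{gain} $t$ replaces $(x_i,x_{i+1})$ by $(x_i-t,x_{i+1}+t)$, where
$0<t\le x_i-x_{i+1}$.

\begin{lemma}\label{lem:drop}
Let $x$ have length $m$ and drop $\delta$.
\begin{enumerate}
\item We have $x_i-x_l\le\delta$ for $i<l$. The spreads of the pieces add up to
at most $\delta$, and $\delta$ is at most the spread of $x$.
\item Changing each term by at most $1/4$ changes the drop by at most $m/2$.
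\item Moves do not increase the maximum or the drop, and do not decrease the
minimum. In a sequence of moves, let $G_i$ be the total gain at $i$, and let
$\gamma=\sum G_i$. Then $\gamma\le m^2\delta$, and $G_i^2\le2\gamma\delta$ for
all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
A number $y$ that is not a term lies outside $Y$ exactly when all terms below
$y$ precede all terms above $y$. If such a $y$ lay between the minimum and the
maximum of a piece, it would give a cut inside that piece. Since the ranges of
the pieces have disjoint interiors, (1) follows. In (2), the set $Y$ changes
only within distance $1/4$ of the terms.

For (3), the two new terms of a move lie between the two old ones. If $y\notin Y$
is not a term, then the old ones are on the same side of $y$, so $y$ stays
outside $Y$. This gives the first claim. No move takes place at a cut, so each
term stays in the range of its original piece and changes by at most $\delta$ in
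all. With $G_0=G_m=0$, this says that $|G_i-G_{i-1}|\le\delta$. Hence
$G_i\le i\delta$ and $\gamma\le m^2\delta$. If $\delta>0$ we also get
$\gamma\ge\sum_{l\ge0}\max(0,G_i-l\delta)\ge G_i^2/(2\delta)$, and if $\delta=0$
there are no moves.
\end{proof}

Fix an integer $k\ge768^{1/\e}$ and put $\Delta(m):=100\,m^{1+\e}$. For an
interval $I$ of indices, let $\pi_I$ be the projection orthogonal to the basis
vectors that precede $I$. The procedure below applies a unimodular
transformation to $(b_i)_{i\in I}$. It takes its decisions from numbers
$\tilde x_i$ that are, up to a common additive constant, within $1/4$ of the
current $x_i$. The proof of Theorem~\ref{thm:lat} explains how it obtains them.

\begin{alg}\label{alg:reduce}
$\Reduce(I)$, where $m=|I|$.
\begin{enumerate}
\item If $m=1$, do nothing.
\item If $I=\{i,i+1\}$ and $\tilde x_i-\tilde x_{i+1}>3$, change $b_i,b_{i+1}$
so that $\pi_I(b_i)$ is within a factor $2^{1/4}$ of a shortest nonzero vector
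of the projected lattice. For any other $I$ of length $2$, do nothing.
\item If $m\ge3$, divide $I$ into $q:=\min(k,m)$ consecutive blocks
$A_1,\dots,A_q$ of lengths $\lfloor m/q\rfloor$ or $\lceil m/q\rceil$. The
operation $\Merge(j)$ calls $\Reduce(J)$ for each piece $J$ of the restriction
of $\tilde x$ to $A_j\cup A_{j+1}$. A \emph{sweep} consists of
$$ \Merge(1),\dots,\Merge(q-1),\quad\text{then}\quad
\Merge(q-1),\dots,\Merge(1). $$
Perform sweeps as long as the drop of $\tilde x$ on $I$ exceeds $\Delta(m)-m/2$.
\end{enumerate}
\end{alg}

\begin{lemma}\label{lem:sweep}
$\Reduce(I)$ terminates, changes the profile by moves inside $I$, and leaves a
drop of at most $\Delta(m)$ on $I$. Let $\sigma$ be the initial spread on $I$,
and let $\Gamma$ be the total gain. The number of sweeps is $O(\log(\sigma+2))$.
The calls $\Reduce(J)$ made directly by $\Reduce(I)$, with initial spreads
$\sigma_J$, satisfy
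\begin{equation}\label{eq:amort}
\sum_J(\sigma_J+1)\le6k\bigl(2\sigma+512k^4\Gamma/m^2\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Let $m=2$. If nothing is done, the drop is at most $7/2$. Otherwise
$x_i-x_{i+1}>5/2$. The new value of $x_i$ is at least $x_{i+1}$, because no
nonzero vector is shorter than the least Gram--Schmidt norm. By Hermite's
inequality it is at most $(x_i+x_{i+1})/2+1$. So the change is a move, and the
final drop is at most $2$.

Let $m\ge3$, and use induction on $m$. Put $D:=4$ if $m\le k$, and
$D:=2\Delta(4m/k)$ if $m>k$. In the first case a double block $A_j\cup A_{j+1}$
has length $2$, and in the second it has length at most $4m/k$. During
$\Merge(j)$ the maximum of $x$ on a piece never exceeds its minimum on the next
piece by more than $1/2$. Since $\Delta$ is superadditive, $\Merge(j)$ leaves a
drop of at most $D$ on $A_j\cup A_{j+1}$.

By Lemma~\ref{lem:drop}(2), the drop on $I$ is at most $\Delta(m)$ when the loop
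stops. At the start of a sweep it is some $\delta\ge\Delta(m)/2$. The choice of
$k$ ensures $\Delta(m)/2\ge12qD$ in both cases.

\emph{Claim: a sweep either halves the drop or has gain
$\gamma>m^2\delta/(512k^4)$.} Let $y_j$ be the mean of $x$ on $A_j$ before the
sweep. The sum over a block is changed only by moves at its two ends, and every
block has length at least $m/(2q)$. By Lemma~\ref{lem:drop}(3), the mean on
$A_j$ stays within
$$ \rho:=2q\sqrt{2\gamma\delta}/m $$
of $y_j$ throughout the sweep. Write $\max A$ and $\min A$ for the extreme
values of the current profile on $A$. Just after any $\Merge(j)$ we have
$\max A_j\le\min A_{j+1}+D$. So the first half of the sweep leaves
\begin{equation}\label{eq:forward}
\max A_j\le y_{j+1}+\rho+D\qquad(1\le j<q).
\end{equation}
Consider the moment just after $\Merge(j)$ in the second half. The block
$A_{j+1}$ is now final; let $z$ be its minimum. We have $\max A_j\le z+D$, and
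hence $y_j\le z+D+\rho$. If $j>1$, the block $A_{j-1}$ has not been touched
since the first half, so \eqref{eq:forward} gives
$\max A_{j-1}\le z+2D+2\rho$. The next operation, $\Merge(j-1)$, does not raise
the maximum on $A_{j-1}\cup A_j$. Therefore, at the end of the sweep,
$$ \max A_j\le\min A_{j+1}+2D+2\rho\qquad(1\le j<q). $$
Each block has final drop at most $D$. Adding the contributions of the blocks
and of their boundaries, the final drop on $I$ is at most
$$ 3qD+2q\rho\le\delta/4+4q^2\sqrt{2\gamma\delta}/m. $$
If this exceeds $\delta/2$, then $\gamma>m^2\delta/(512q^4)$. The claim follows.

From a profile with drop $\delta$, all further moves together gain at most
$m^2\delta$. So after at most $1024k^4+1$ sweeps the drop has been halved or the
loop has stopped. This bounds the number of sweeps. Next, add up the initial
drops $\delta$ of all sweeps. The sweeps that halve the drop contribute at most
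$2\sigma$, because the drop never increases. By the claim, the others contribute
at most $512k^4\Gamma/m^2$.

Finally, in a sweep with initial drop $\delta$, the pieces of one $\Merge$
satisfy $\sum_J\sigma_J\le\delta+m$ by Lemma~\ref{lem:drop}(1) and (2). Hence
$\sum_J(\sigma_J+1)\le\delta+2m\le3\delta$. A sweep has fewer than $2k$ merges,
which proves \eqref{eq:amort}.
\end{proof}

The linear algebra consists of a block Cholesky decomposition and the size
reduction of Seysen~\cite{Sey}, which is used for the same purpose in
\cite{KEF}. We include the error analysis.

\begin{lemma}\label{lem:normal}
Let $C$ be a nonsingular $m\times m$ integer matrix with
$\|C^{\pm1}\|\le2^\beta$, where $\beta\ge\log(2m)$. In time
$\Ot(m^\theta\beta)$ one can compute an upper unitriangular integer matrix $V$,
and an upper triangular dyadic matrix $R$ with positive diagonal, such that
$N:=\diag(R)^{-1}R$ satisfies $\|N^{\pm1}\|\le m^{\lceil\log m\rceil}$ and
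$$ \bigl|\log(\|Rz\|/\|CVz\|)\bigr|\le2^{-\beta}\qquad(0\ne z\in\R^m). $$
\end{lemma}
\begin{proof}
All matrices are split into blocks of sizes $m_1=\lceil m/2\rceil$ and
$m_2=\lfloor m/2\rfloor$. A triangular matrix $T$ with
$\|T^{\pm1}\|\le2^{O(\beta)}$ can be inverted to $O(\beta)$ bits within the
stated time. Indeed, the off-diagonal block of the inverse is
$-T_{11}^{-1}T_{12}T_{22}^{-1}$, and each of the $\lceil\log m\rceil$ levels of
this recursion loses $O(\beta)$ bits.

Put $\zeta:=2^{-5\beta}$. For a symmetric dyadic $G$ with least eigenvalue above
$2m\zeta$, we construct a triangular $R_0$ with
$\|R_0^\tr R_0-G\|\le(2m-1)\zeta$. For $m=1$, take an approximate square root.
Otherwise obtain $R_{11}$ from $G_{11}$ recursively, and find $R_{12}$ with
$\|R_{11}^\tr R_{12}-G_{12}\|\le\zeta$. Then obtain $R_{22}$ recursively from
$G_{22}-R_{12}^\tr R_{12}$. The latter matrix is exactly the Schur complement in
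a matrix at distance at most $2m_1\zeta$ from $G$. So its spectrum lies within
$2m_1\zeta$ of the interval spanned by that of $G$, and the errors add up as
claimed. Starting from $G=C^\tr C$, all spectra stay in
$[2^{-2\beta-1},2^{2\beta+1}]$, so the entries of $R_0$ can be rounded to a
fixed number $O(\beta)$ of binary places. We get
$|\log(\|R_0z\|/\|Cz\|)|\le2^{-\beta}$.

Now let $N_0:=\diag(R_0)^{-1}R_0$, with blocks $N_1,N_{12},N_2$. Find $V_1,V_2$
recursively for $N_1,N_2$, and put $N_i':=N_iV_i$. Choose an integer matrix $Z$
such that the entries of $E:=Z+N_1'^{-1}N_{12}V_2$ lie in $[-1,1]$. Put
$$ V:=\begin{pmatrix}V_1&V_1Z\\0&V_2\end{pmatrix},\quad\text{so that}\quad
N_0V=\begin{pmatrix}N_1'&N_1'E\\0&N_2'\end{pmatrix},\quad
(N_0V)^{-1}=\begin{pmatrix}N_1'^{-1}&-EN_2'^{-1}\\0&N_2'^{-1}\end{pmatrix}. $$
Each level multiplies the bound for the norms by at most $1+\|E\|\le m$. The
entries of $V_i=N_i^{-1}N_i'$ have $O(\beta+\log^2m)$ bits, so the time bound
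holds. Take $R:=R_0V$.
\end{proof}

We say that we \emph{normalize} $C$ when we replace it by $CV$. This does not
change the profile of its columns.

\begin{theorem}\label{thm:lat}
Let $B$ be a nonsingular $d\times d$ integer matrix with
$\|B^{\pm1}\|\le2^\beta$, where $\beta\ge1$. In deterministic time
$\Ot(d^\theta\beta)$ one can compute a basis $b_1,\dots,b_d$ of $B\Z^d$, and its
profile to within $1/4$, such that
$$ \|b_i\|\le2^{110\,d^{1+\e}}\|b_j^*\|\qquad(1\le i\le j\le d). $$
\end{theorem}
\begin{proof}
We may assume $d\ge2$. We run $\Reduce(\{1,\dots,d\})$. In the analysis every
transformation acts at once on the true basis, and $x$ is always the true
profile. The calls themselves work with approximations.

A call on $I$ at recursion depth $j<d$, with initial spread $\sigma$, receives
an $m\times m$ integer matrix $C$ with two properties:
\begin{enumerate}
\item[(a)] $\|C^{\pm1}\|\le2^{O(\sigma+\log^2d)}$;
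\item[(b)] for some constant $c$ and all $z\ne0$, the number
$\log\bigl(\|Cz\|/\|\pi_I(\sum_{i\in I}z_ib_i)\|\bigr)$ is within $(j+1)/(16d)$
of $c$.
\end{enumerate}
It keeps the accumulated transformation $U$ and the product $CU$ exactly, and it
returns $U$. Property (b) remains true for $CU$ and the transformed basis.

The call normalizes $CU$ at the start and after every $\Merge$ or step (2), with
error at most $1/(32d)$. A two-sided bound such as (b) is preserved when some
coordinates are set to zero and when both norms are minimized over some others.
So the diagonal of $R$ yields the $\tilde x_i$ with the required accuracy. For
the same reason, the principal block $R_J$ of $R$ approximates the projected
block on any subinterval $J$. That block is unaffected by the calls on the other
pieces of a $\Merge$.

The inverse of the block $N_J$ is the corresponding block of $N^{-1}$, so
$\|N_J^{\pm1}\|\le d^{\lceil\log d\rceil}$. To form the input of $\Reduce(J)$,
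multiply $R_J$ by a power of $2$ that brings its least diagonal entry within a
factor $2$ above $64d^{2+\lceil\log d\rceil}$, and round to integers. This adds
at most $1/(32d)$ to the error in (b). It also gives (a) with $\sigma_J$ in
place of $\sigma$, and with a constant that does not depend on the depth. The
input of the first call is formed in the same way after normalizing $B$. Step
(2) is done by reducing the binary quadratic form of $CU$, which takes
quasi-linear time~\cite{Sch91}.

The profile on $I$ stays in its initial range. So after each normalization the
matrices $CU$, $U$ and their inverses have norm $2^{O(\sigma+\log^2d)}$. The same
holds for the matrices returned by the recursive calls, since
$\sigma_J\le\sigma$. In every call $\sigma\le2\beta$. By Lemmas~\ref{lem:sweep}
and~\ref{lem:normal}, there is thus a $\Lambda=\log^{O(1)}(d\beta)$ such that
$\Lambda m^\theta(\sigma+1)$ bounds the whole cost of a call with $m\le k$, and
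the cost of any other call apart from its recursive calls.

We claim that the whole cost of any call is at most
\begin{equation}\label{eq:cost}
2\Lambda\bigl(m^\theta(\sigma+1)+256k^4m^{\theta-2}\Gamma\bigr).
\end{equation}
Let $m>k$. The recursive calls have length at most $4m/k$, and their gains add
up to $\Gamma$. By induction and \eqref{eq:amort}, they cost at most
$$ 2\Lambda\Bigl((4m/k)^\theta\,6k\bigl(2\sigma+512k^4\Gamma/m^2\bigr)
+256k^4(4m/k)^{\theta-2}\Gamma\Bigr). $$
Since $\theta\ge2+\e$, we have $6k(4/k)^\theta\le1/4$ and
$(4/k)^{\theta-2}\le1/2$. So this is at most
$\Lambda m^\theta\sigma+512k^4\Lambda m^{\theta-2}\Gamma$, and \eqref{eq:cost}
follows. For the first call, $\sigma\le2\beta$ and $\Gamma\le d^2\sigma$, so the
cost is $\Ot(d^\theta\beta)$.

Finally, apply the transformation to the true basis and normalize it once more.
This also gives the approximate profile. For $i\le j$ we get
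$$ \|b_i\|\le4d^{\lceil\log d\rceil}\max_{l\le i}\|b_l^*\|
\le4d^{\lceil\log d\rceil}2^{\Delta(d)}\|b_j^*\|
\le2^{110\,d^{1+\e}}\|b_j^*\|. \qedhere $$
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:knap}]
Apply Theorem~\ref{thm:lat} to
$$ B:=\begin{pmatrix}I_d&0\\ \Xi&2^\kappa I_m\end{pmatrix},\qquad
B^{-1}=\begin{pmatrix}I_d&0\\ -2^{-\kappa}\Xi&2^{-\kappa}I_m\end{pmatrix}, $$
with $\beta=O(\kappa+\log d)$. A vector $e$ of size at most $2^t$ forms the first
$d$ entries of a lattice vector of norm at most $T:=4d^22^t$. Conversely, the
first $d$ entries of a lattice vector $b$ form a vector of size at most
$2d\|b\|$.

Let $j$ be the last index at which the computed profile is at most
$\lceil\log T\rceil+1$, or $0$ if there is none. Return the first $d$ entries of
$b_1,\dots,b_j$. Since $\|b_i^*\|>T$ for $i>j$, every lattice vector of norm at
most $T$ lies in $\Z b_1+\dots+\Z b_j$. Since $\|b_j^*\|\le8T$, the vectors
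returned have size at most $16dT\cdot2^{110(3d)^{1+\e}}\le2^{t+a(d)}$.
\end{proof}

\section{The lifting}\label{sec:lift}

Ordinary Hensel lifting treats all local factors at the same precision. To
profit from \eqref{eq:total}, we must lift a few of them very far without
computing their cofactor. This is possible because $f$ has short coefficients.

For a monic $F$ of degree $D$, let $\res(A/F)$ be the coefficient of $X^{-1}$ in
the expansion of $A/F$ in powers of $1/X$. This is also the coefficient of
$X^{D-1}$ in $A\bmod F$. Let $R:=(\Z/P^\mu\Z)[X]/(F)$. The matrix
$(\res(X^{i+j}/F))_{0\le i,j<D}$ is antitriangular with ones on the
antidiagonal. Hence the additive characters of $R$ are exactly the maps
$$ \psi_c(A):=P^{-\mu}\res(cA/F)\in\R/\Z\qquad(c\in R), $$
each occurring once. The next lemma adapts the inverse Kronecker substitution
and the multimodular evaluation of Kedlaya and Umans~\cite{KU}.

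\begin{lemma}\label{lem:KU}
Each of the following can be computed in time $\Ot(n^\e(n+D\mu)\log P)$:
\begin{enumerate}
\item the image in $R$ of a given $A\in\Z[X]$ with $\deg A\le n$ and
$\|A\|_\infty\le P$;
\item for a given $c\in R$, all $\psi_c(X^k)$ with $0\le k<n$, to within
$P^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $m:=\lceil4/\e\rceil$ and $b:=\lceil(n+1)^{1/m}\rceil$, so that $b^m=O(n)$
and $b^4=O(n^\e)$. Map $\Z[X,T]$ onto $R$ by $T\mapsto P$. For $0\le l<m$,
compute $X^{b^l}$ in $R$ by repeated squaring. Lift it to $y_l\in\Z[X,T]$, with
$\deg_Xy_l<D$, $\deg_Ty_l<\mu$ and coefficients in $[0,P)$. If $k<b^m$ has
digits $k_l$ in base $b$, then $Y_k:=\prod_ly_l^{k_l}$ maps to $X^k$, and
$$ \deg_XY_k<mbD,\qquad \deg_TY_k<mb\mu,\qquad \|Y_k\|_1\le(D\mu P)^{mb}. $$
Put $S:=(mb)^2D\mu$. Let $\mathcal M$ be the $S\times b^m$ matrix whose columns
hold the coefficients of the $Y_k$. We do not write this matrix down.

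For (1), multiply $\mathcal M$ by the coefficient vector of $A$, substitute
$T=P$, and reduce. For (2), note that
$$ \psi_c(X^k)=\sum_{i,j}\mathcal M_{(i,j),k}\,P^j\psi_c(X^i). $$
One power series division gives the $\psi_c(X^i)$ for $i<mbD$. Let $E$ be
minimal with $P^{E-2}\ge(D\mu P)^{mb}$. The first $E$ digits in base $P$ of
$P^j\psi_c(X^i)\bmod1$ are a block of the digits of $\psi_c(X^i)$; they form an
integer $z_{(i,j)}$. Then $P^{-E}\mathcal M^\tr z$ gives the required
approximations.

In both cases it remains to multiply $\mathcal M$ or $\mathcal M^\tr$ by an
integer vector, where the entries of the vector and of the result have
$\Ot(b\log P)$ bits. By Chinese remaindering it suffices to do this modulo
$\Ot(b\log P)$ primes $q>S$. These can be taken of size $\Ot(S+b\log P)$ and
found with a sieve.

Fix such a $q$. Substitute $T=X^{mbD}$, so that the $Y_k$ become univariate of
degree less than $S$. Then $\mathcal M\equiv\mathcal V^{-1}\mathcal E\bmod q$,
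where $\mathcal V$ is the Vandermonde matrix of the points $0,\dots,S-1$ and
$$ \mathcal E_{i,k}:=\prod_l\eta_{i,l}^{k_l},\qquad
\eta_{i,l}:=y_l(i)\bmod q\ \in[0,q). $$
Computing the $\eta_{i,l}$ takes time $\Ot(S)$. So does a product by
$\mathcal V^{-1}$, or by its transpose~\cite{KL}.

Regard $\mathcal E$ as an integer matrix. Its product, or that of its transpose,
with a vector with entries in $[0,q)$ has entries of $\Ot(b)$ bits. So we may
compute it modulo $\Ot(b)$ primes $q'$ of size $\Ot(b)$. Modulo $q'$ we have
$\mathcal E=\Sigma\,\mathcal V_0^{\otimes m}$. Here
$\mathcal V_0=(\eta^j)_{\eta\in\F_{q'},\,0\le j<b}$, and row $i$ of $\Sigma$
selects the point $(\eta_{i,l})_l\in\F_{q'}^m$. Applying the $m$ tensor factors
one at a time, a product by this matrix or its transpose costs
$\Ot(S+b^{m+1})$. The total is
$\Ot(b^2(S+nb)\log P)=\Ot(b^4(n+D\mu)\log P)$.
\end{proof}

\begin{proposition}\label{prop:lift}
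Suppose that the weights lie in $\{1,2,4,\dots,2^\nu\}$ and satisfy
\eqref{eq:total}. Given the $f_i\bmod P$, one can draw $\chi$ in expected time
$\Ot(n^{1+\e}\tau)$.
\end{proposition}
\begin{proof}
Group the local factors by weight. For a weight $\mu$ that occurs, let $F$ be the
product of the $f_i$ with $\mu_i=\mu$, and put $D:=\deg F$. Then
$D\mu=\Ot(n)$, and $\mathcal R$ is the product of the at most $\nu+1$ rings
$R=\Z_p[X]/(P^\mu,F)$.

We lift $F$ from precision $P$ to precision $P^\mu$ by repeated doubling. Let
$\tilde F\equiv F\bmod Q$ be monic. By Lemma~\ref{lem:KU}(1) we can compute $A$
and $B$ of degree less than $D$ with
$$ f\equiv A\tilde F+B \bmod (Q^2,\tilde F^2). $$
Here $Q\mid B$. Also $A$ is invertible modulo $(p,\tilde F)$, and we invert it
modulo $(Q,\tilde F)$ by Newton iteration. The usual Hensel step shows that
$\tilde F+(BA^{-1}\bmod\tilde F)$ divides $f$ modulo $Q^2$. By uniqueness it is
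$F\bmod Q^2$. Once $F\bmod P^\mu$ is known, one more reduction of $f$ modulo
$(P^\mu,F^2)$ gives the image of $f/F$ in $R$. Ordinary Hensel lifting, applied
to $F$, gives its factors $f_i\bmod P^\mu$ in time $\Ot(D\mu\tau)$.

Choose $c\in R$ uniformly for each group, and let $\psi$ be the sum of the
$\psi_c$. Lemma~\ref{lem:KU}(2) gives the $\psi(X^k)$ to within
$(\nu+1)P^{-2}\le1/(2P)$, and rounding gives the $\lambda_k$. The polynomial
$\Phi_i$ vanishes in every group except the one containing $f_i$. For that
group,
$$ \psi(\Phi_i)=P^{-\mu}\res\bigl(c\,(f/F)\,f_i'/f_i\bigr). $$
All these values are obtained with one remainder tree per group.

Finally draw the $\rho_k$, and let $\hat c$ be the polynomial part of
$f\sum_k(\rho_k-\lambda_k)X^{-k-1}$ modulo $P$. Then $\hat c/f$ agrees with this
sum up to $O(X^{-n-1})$. Writing $\Phi_i=\sum_k\Phi_{i,k}X^k$, we get
$$ \sum_k(\rho_k-\lambda_k)\Phi_{i,k}\equiv\res(\hat c\,f_i'/f_i)\bmod P. $$
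One more remainder tree gives these values, and hence $\chi$. In all,
Lemma~\ref{lem:KU} was used $O(\nu^2)$ times, and the remaining work is
$\Ot(n\tau)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{The deterministic case}\label{sec:det}

Without random choices we return to the method of \cite{LLL}, and cut its
congruences into digits with Lemma~\ref{lem:window}.

\begin{theorem}\label{thm:det}
For every $\e>0$, any $f\in\Z[X]$ of degree $n\ge1$ with $\|f\|_2\le2^h$ can be
factored in $\Q[X]$ in deterministic time $\Ot(n^{\omega+\e}(n+h))$.
\end{theorem}
\begin{proof}
The primitive squarefree part and its discriminant are computed in time
$\Ot(n^2(n+h))$ \cite[Chapter 11]{GG}. The least admissible prime is
$p=\Ot(n(n+h))$. Shoup's algorithm~\cite{Sho} factors modulo $p$ in time
$\Ot(p^{1/2}n^{2+\e})$, which is within the bound. Multiplicities are recovered
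as in Theorem~\ref{thm:main}. So, after replacing $h$ by $h+n$, we are in the
setting of Section~\ref{sec:not}. Put $a:=a(n+1)$ and $\tau:=h+2n+a$. Lift all
local factors modulo $P^n$, in time $\Ot(n^2\tau)$.

Take a local factor $f_i$ whose rational factor $g$ has not yet been found. For
$D=d_i,2d_i,4d_i,\dots$, capped at $n$, do the following. Put
$\mu:=\lceil D/d_i\rceil$. For $A\in\Z[X]$ of degree at most $D$, let $c_l(A)$ be
the coefficient of $X^l$ in $A\bmod f_i$. Apply Proposition~\ref{prop:knap} in
dimension $D+1$ to the $d_i\mu\le2D$ linear forms
$$ A\longmapsto P^{j-\mu}c_l(A)\in\R/\Z\qquad(0\le l<d_i,\ 0\le j<\mu), $$
with $t:=\tau$ and $\kappa:=\tau+a+\lceil\log(2P)\rceil$. Each form is given by
$O(1)$ digits in base $P$ of the $c_l(X^k)$, so the input is built in time
$\Ot(D^2\tau)$.

Every output $A$ satisfies $\|A\|_1\le(n+1)2^{\tau+a}\le2^{2\tau}$. All the
forms take values within $1/(2P)$ of $0$ at $A$. Lemma~\ref{lem:window} then
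gives $P^\mu\mid c_l(A)$ for all $l$, that is, $A\equiv0\bmod(P^\mu,f_i)$.
Compute the gcd of the outputs modulo $p$. If it is nonzero, let $S$ be the set
of local factors whose reductions divide it. Test the partition into $S$ and its
complement with Lemma~\ref{lem:test}.

Suppose that $\deg g\le D$. Then $g$ has size at most $2^\tau$, so it lies in the
span of the outputs. It also divides each output by Lemma~\ref{lem:res}, because
$\|A\|_1^{\deg g}M(g)^D\le2^{3\tau D}<P^{\mu d_i}$. So the gcd is $g\bmod p$ up
to a unit, and the test returns $g$. Conversely, if the test succeeds, it returns
a divisor of $f$ of degree at most $D$ that is divisible by $f_i$. Hence
$\deg g\le D$. The search for $g$ therefore stops with the correct answer at some
$D<2\deg g$.

The lattice reductions cost $\sum_j\Ot((\deg g_j)^\theta\tau)=\Ot(n^\theta\tau)$.
There are $\Ot(n)$ attempts, and the remaining work on them is $\Ot(n^2\tau)$ in
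total. Since $\tau=O(h+n^{1+\e})$, replacing $\e$ by $\e/2$ gives the theorem.
\end{proof}

\begin{remark}
One would like to factor in time $(n(n+h))^{1+o(1)}$ for all $n$ and $h$.
Theorem~\ref{thm:main} reaches this, up to the factor $n^\e$, when
$h\ge n^\omega$, and also whenever a small prime with $r\le\sqrt n$ is known. We
do not reach it in general. Some polynomials have $r\ge n/2$ for every
admissible prime, and then the basis passed to Theorem~\ref{thm:lat} already has
at least $n^3$ bits. Removing the randomness from \eqref{eq:main} would include a
deterministic squarefree factorization that is almost linear in $nh$ for large
$h$; see the discussion in \cite{FN}. We also leave open whether
Theorem~\ref{thm:prec} holds with all weights bounded.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADV} J.~Alman, R.~Duan, V.~Vassilevska Williams, Y.~Xu, Z.~Xu and
R.~Zhou, \emph{More asymmetry yields faster matrix multiplication}, SODA 2025.

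\bibitem{Bel} K.~Belabas, \emph{A relative van Hoeij algorithm over number
fields}, J. Symbolic Comput. \textbf{37} (2004), 641--668.

\bibitem{BHKS} K.~Belabas, M.~van Hoeij, J.~Kl\"uners and A.~Steel,
\emph{Factoring polynomials over global fields}, J. Th\'eor. Nombres Bordeaux
\textbf{21} (2009), 15--39; first version on arXiv, 2004.

\bibitem{BLSSW} A.~Bostan, G.~Lecerf, B.~Salvy, \'E.~Schost and B.~Wiebelt,
\emph{Complexity issues in bivariate polynomial factorization}, ISSAC 2004.

\bibitem{FN} Y.~Feng and I.~Nir, \emph{Finding integer roots of polynomials in
nearly optimal time}, arXiv:2611.04730.

\bibitem{GG} J.~von zur Gathen and J.~Gerhard, \emph{Modern computer algebra},
3rd ed., Cambridge University Press, 2013.

\bibitem{GSSV} S.~Gupta, S.~Sarkar, A.~Storjohann and J.~Valeriote,
\emph{Triangular $x$-basis decompositions and derandomization of linear algebra
algorithms over $K[x]$}, J. Symbolic Comput. \textbf{47} (2012), 422--453.

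\bibitem{HHN} W.~Hart, M.~van Hoeij and A.~Novocin, \emph{Practical polynomial
factoring in polynomial time}, ISSAC 2011.

\bibitem{Hoe} M.~van Hoeij, \emph{Factoring polynomials and the knapsack
problem}, J. Number Theory \textbf{95} (2002), 167--189.

\bibitem{HN} M.~van Hoeij and A.~Novocin, \emph{Gradual sub-lattice reduction
and a new complexity for factoring polynomials}, Algorithmica \textbf{63}
(2012), 616--633; arXiv:1002.0739.

\bibitem{KL} E.~Kaltofen and Y.~N.~Lakshman, \emph{Improved sparse multivariate
polynomial interpolation algorithms}, ISSAC 1988.

\bibitem{KU} K.~S.~Kedlaya and C.~Umans, \emph{Fast polynomial factorization and
modular composition}, SIAM J. Comput. \textbf{40} (2011), 1767--1802.

\bibitem{KEF} P.~Kirchner, T.~Espitau and P.-A.~Fouque, \emph{Towards faster
polynomial-time lattice reduction}, CRYPTO 2021.

\bibitem{KS} H.~Koy and C.~P.~Schnorr, \emph{Segment LLL-reduction of lattice
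bases}, CaLC 2001.

\bibitem{Lec} G.~Lecerf, \emph{New recombination algorithms for bivariate
polynomial factorization based on Hensel lifting}, Appl. Algebra Engrg. Comm.
Comput. \textbf{21} (2010), 151--176.

\bibitem{LLL} A.~K.~Lenstra, H.~W.~Lenstra, Jr. and L.~Lov\'asz, \emph{Factoring
polynomials with rational coefficients}, Math. Ann. \textbf{261} (1982),
515--534.

\bibitem{Mah} K.~Mahler, \emph{On the zeros of the derivative of a polynomial},
Proc. Roy. Soc. London Ser. A \textbf{264} (1961), 145--154.

\bibitem{NS} A.~Neumaier and D.~Stehl\'e, \emph{Faster LLL-type reduction of
lattice bases}, ISSAC 2016.

\bibitem{NSV} A.~Novocin, D.~Stehl\'e and G.~Villard, \emph{An LLL-reduction
algorithm with quasi-linear time complexity}, STOC 2011.

\bibitem{OAI} OpenAI, \emph{An upper bound of $9/4$ for the matrix
multiplication exponent}, preprint, 2026, \url{github.com/openai/math}.

\bibitem{QS} C.~Qin and X.~Sun, \emph{Deterministic primality testing in nearly
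cubic time under GRH}, arXiv:2612.17054.

\bibitem{RH} K.~Ryan and N.~Heninger, \emph{Fast practical lattice reduction
through iterated compression}, CRYPTO 2023.

\bibitem{Sch84} A.~Sch\"onhage, \emph{Factorization of univariate integer
polynomials by Diophantine approximation and an improved basis reduction
algorithm}, ICALP 1984.

\bibitem{Sch91} A.~Sch\"onhage, \emph{Fast reduction and composition of binary
quadratic forms}, ISSAC 1991.

\bibitem{Sey} M.~Seysen, \emph{Simultaneous reduction of a lattice basis and its
reciprocal basis}, Combinatorica \textbf{13} (1993), 363--376.

\bibitem{Sho} V.~Shoup, \emph{On the deterministic complexity of factoring
polynomials over finite fields}, Inform. Process. Lett. \textbf{33} (1990),
261--267.

\bibitem{Zas} H.~Zassenhaus, \emph{On Hensel factorization I}, J. Number Theory
\textbf{1} (1969), 291--311.

\end{thebibliography}

\end{document}
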